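\documentclass[reqno,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\title{Total curvature and Morse index of minimal hypersurfaces without area bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\en}{\mathbf{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
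For a minimal hypersurface of dimension $3\le n\le 6$, we prove that the part of the total curvature lying above the curvature scale of the ambient manifold is at most a dimensional constant times the Morse index. The hypersurface may be embedded, or immersed and two-sided, and no area bound is assumed. It follows that the total curvature and all Betti numbers of a closed minimal hypersurface are bounded linearly by index plus area, and that index and total curvature are comparable in Euclidean space. We also show that the concentrating total curvature is quantised along every sequence of bounded index, whether or not the areas are bounded.
\end{abstract}

%------------------------------------------------------------------
\section{Introduction and main results}

This article compares two scale-invariant measures of the complexity of a minimal hypersurface $M^n$ in a Riemannian manifold $N^{n+1}$: its Morse index and its total curvature
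\[
\A(M):=\int_M|A|^n .
\]
One direction is classical. When $M$ and $N$ are closed and $n\ge3$, Cheng--Tysk \cite{CT94} proved that
\begin{equation}\label{eq:CT}
\ind(M)\le C(N)\big(\A(M)+\h^n(M)\big).
\end{equation}

In the other direction, Buzano--Sharp \cite{BS18} studied sequences of closed embedded minimal hypersurfaces with bounded index and area, for $2\le n\le6$. They showed that in the limit the total curvature splits into that of a limit hypersurface and that of finitely many Euclidean bubbles. Hence $\A(M)$ is bounded by some function of the index and the area, but the proof gives no information on this function. Chodosh--Ketover--Maximo \cite{CKM17} obtained topological bounds of the same kind. Song \cite{So23} then bounded the Betti numbers by $C(1+\ind(M))$, with $C$ depending on an area bound, and conjectured that for surfaces the genus is at most $C(N)(\ind(M)+\h^2(M))$. Caniato \cite{Ca26} recently proved this conjecture by complex-analytic methods, and asked whether the same additive bound holds for all Betti numbers when $3\le n\le 6$.

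In Euclidean space, Tysk \cite{T89} showed that finite index and Euclidean volume growth imply finite total curvature for $3\le n\le6$. The stable Bernstein theorem, which needs no growth assumption, is due to Chodosh--Li \cite{CL24} for $n=3$, Chodosh--Li--Minter--Stryker \cite{CLMS} for $n=4$, Mazet \cite{Ma24} for $n=5$ and Hong--Li--Wang \cite{HLW} for $n=6$. The first two of these papers also remove the growth assumption from Tysk's theorem in their dimensions. None of these results gives a rate in terms of the index.

Our aim is to prove the converse of \eqref{eq:CT} in the whole range $3\le n\le6$, and to remove the area bound and embeddedness from the quantisation theorem of \cite{BS18}. We first fix some terminology. We say that $N$ has \emph{geometry bounded by $\Lambda>0$} if it is complete and
\[
|Rm_N|\le\Lambda^2,\qquad|\D Rm_N|\le\Lambda^3,\qquad inj_N\ge\Lambda^{-1}.
\]
A \emph{minimal hypersurface} is a smooth complete minimal immersion without boundary which is either two-sided or a proper embedding. Let $Q$ be its second variation form. We write $\ind_\Lambda(M)$ for the supremum of the dimensions of spaces of compactly supported normal fields on which $Q(v,v)+\Lambda^2\int|v|^2$ is negative definite. For closed $M$ this is the number of Jacobi eigenvalues below $-\Lambda^2$. Clearly $\ind_\Lambda(M)\le\ind(M)$.

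\begin{theorem}\label{thm:main}
Let $3\le n\le6$. There is a constant $C=C(n)$ such that, if $N^{n+1}$ has geometry bounded by $\Lambda$, every minimal hypersurface $M^n$ in $N$ satisfies
\[
\int_{\{|A|>C\Lambda\}}|A|^n\le C\ind_\Lambda(M).
\]
\end{theorem}

\begin{cor}\label{cor:closed}
Let $3\le n\le6$ and let $N^{n+1}$ be closed. For every closed minimal hypersurface $M$ in $N$ and every field $\mathbb F$,
\[
\A(M)+\sum_{i=0}^nb_i(M;\mathbb F)\le C(n)\ind(M)+C(N)\,\h^n(M).
\]
In particular, $\A(M)+\h^n(M)$ and $\ind(M)+\h^n(M)$ agree up to a factor depending only on $N$.
\end{cor}

This answers Caniato's question affirmatively.

\begin{cor}\label{cor:Rn}
Let $3\le n\le6$. Every minimal hypersurface $\Sigma^n$ in $\R^{n+1}$ satisfies
\[
C(n)^{-1}\ind(\Sigma)\le\A(\Sigma)\le C(n)\ind(\Sigma).
\]
\end{cor}

The quantisation theorem takes the following form.

\begin{theorem}\label{thm:quant}
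Let $3\le n\le6$, let $N^{n+1}$ be closed, and let $M_k$ be closed minimal hypersurfaces in $N$ with $\ind(M_k)\le I$, or just $\ind_\Lambda(M_k)\le I$ for some fixed $\Lambda$. After passing to a subsequence, there are $J\ge0$ connected non-flat minimal hypersurfaces $\Sigma_1,\dots,\Sigma_J$ in $\R^{n+1}$, obtained as blow-up limits of $M_k$, such that
\[
J\le\sum_{\ell=1}^J\ind(\Sigma_\ell)\le I,\qquad\sum_{\ell=1}^J\A(\Sigma_\ell)\le C(n)I,
\]
and
\begin{equation}\label{eq:quant}
\lim_{K\to\infty}\limsup_{k\to\infty}\bigg|\int_{\{|A_k|>K\}}|A_k|^n-\sum_{\ell=1}^J\A(\Sigma_\ell)\bigg|=0 .
\end{equation}
If the areas are bounded, then moreover $M_k$ converges as a varifold to a closed, possibly disconnected, smooth minimal immersion $M_\infty$, and $\A(M_k)\to\A(M_\infty)+\sum_\ell\A(\Sigma_\ell)$.
\end{theorem}

\begin{remark}
For embedded $M_k$ of bounded area, the last statement is the identity of \cite{BS18}, with $M_\infty$ covering the limit hypersurface. The linear dependence on the index in Theorem \ref{thm:main} is optimal by Corollary \ref{cor:Rn}. The theorem fails for every $n\ge7$, because $\R^{n+1}$ then contains smooth non-flat area-minimising hypersurfaces \cite{BDG}. Our constants are not explicit, and our method does not cover $n=2$, for which we refer to \cite{Ca26}.
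\end{remark}

The proof of Theorem \ref{thm:main} has three parts. In Section \ref{sec:rigid} we prove a Bernstein theorem in which completeness is replaced by an integral condition on a Green function. In Section \ref{sec:neck} we select finitely many points of high curvature, called cores, and bound the total curvature linearly by their number. In Section \ref{sec:count} we average over the pole of the Green function and find that a typical core satisfies the integral condition. A typical core therefore lies near an unstable region, and the number of cores is bounded by the index. Counting unstable regions while discarding long necks is also the strategy of \cite{So23}, where the area bound plays the role that the Green function plays here.

Section \ref{sec:rigid} owes its plan to Hong--Li--Wang \cite{HLW}. From that paper we take the continuation in the exponent, the divergence identities, the use of a nonlinear combination of two test functions, and the final appeal to Brendle's inequality. Earlier Green function arguments appear in \cite{Co12,CL24,CCMMR}, and a Bernstein theorem with singularities for $3\le n\le5$ in \cite{HW26}. The new ingredient in that section is to use, for $n=6$, the Green function of $\Delta+\frac25|A|^2$ instead of $\Delta$. This replaces the computer-verified algebra of \cite{HLW} by a few numerical inequalities that can be checked by hand.

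%------------------------------------------------------------------
\section{Localised rigidity theory}\label{sec:rigid}

We fix the following constants and operator for the rest of the article:
\[
d=n-2,\qquad q=\min\{n,4\},\qquad\beta=\tfrac{23}{20},\qquad
\gamma=\begin{cases}0&n\le5,\\ \frac1{10}&n=6,\end{cases}\qquad
\mathcal L=\Delta+d\gamma|A|^2 .
\]
Let $\omega=|S^{n-1}|$. A \emph{Green function} with pole $o$ is a positive solution of $\mathcal LG=-d\,\omega\,\delta_o$. Near the pole, with $\varrho=\dist(o,\cdot)$, we have $G=\varrho^{-d}+O(\varrho^{1-d})$, and this expansion may be differentiated twice. An \emph{exhaustion} is a sequence of compactly supported Lipschitz functions $0\le\chi_j\le1$ which, on each compact set, equal $1$ for large $j$.

\begin{theorem}\label{thm:rigid}
Let $3\le n\le6$ and let $\Sigma^n\to\R^{n+1}$ be a connected, two-sided, stable minimal immersion without boundary, not necessarily complete. Suppose that there are a Green function $G$ and an exhaustion $\chi_j$ with $\int_\Sigma G^\beta|\D\chi_j|^q\to0$. Then $A\equiv0$.
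\end{theorem}

Put $b=G^{-1/d}$, $f=\log b$, $w=|\D f|$, $p=w^2$ and $a=|A|^2$. Away from the pole,
\begin{equation}\label{eq:f}
\Delta f=d\,p+\gamma a .
\end{equation}
We call an exponent $k$ \emph{reached} if $\int|\D\chi_j|^qb^{-k}\to0$ for some exhaustion. By hypothesis, $d\beta$ is reached. We call $k$ \emph{coercive} if, for some $C$,
\begin{equation}\label{eq:coercive}
\|w\chi\|_{L^q(b^{-k})}\le C\|\D\chi\|_{L^q(b^{-k})}
\end{equation}
for all Lipschitz $\chi\ge0$ with compact support in $\Sigma\setminus\{o\}$. We also fix a smooth function $0\le\theta\le1$ which vanishes near $o$ and equals $1$ outside a compact set.

\begin{lemma}\label{lem:cont}
If every $k\in[k_*,d\beta]$ is coercive, then $k_*$ is reached.
\end{lemma}

\begin{proof}
Replace $\chi$ in \eqref{eq:coercive} by $\chi e^{u(f)}$ with $|u'|\le1/(2C)$ and absorb. This gives \eqref{eq:coercive} with constant $2C$ for every weight $\psi(f)$ with $|(\log\psi)'+k|\le q/(2C)$. In particular, $C$ can be chosen uniformly on $[k_*,d\beta]$.

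Suppose that $k$ in this interval is reached by $\chi_j$, and let $k-q/(2C)\le k'<k$. Apply the inequality with the weight $\min\{b^{-k'},Kb^{-k}\}$ and $\chi=\theta\chi_j$. Letting $j\to\infty$ and then $K\to\infty$ gives $\int\theta^qw^qb^{-k'}<\infty$. Let $\zeta$ be a cut-off equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For large $L$,
\[
\int\big|\D\big(\chi_j\zeta(f-L)\big)\big|^qb^{-k'}\le C_L\int|\D\chi_j|^qb^{-k}+C\int_{\{f>L\}}w^qb^{-k'} .
\]
A diagonal sequence shows that $k'$ is reached. Finitely many such steps lead from $d\beta$ to $k_*$.
\end{proof}

\begin{prop}\label{prop:coercive}
Let $k_3=\frac14$, $k_4=\frac12$ and $k_5=\frac{11}{10}$. If $n\le5$, every $k\in[k_n,d\beta]$ is coercive. If $n=6$, every $k\in(2,d\beta]$ is coercive.
\end{prop}

When $\gamma=0$ and $k<d$, the identity $\dv(b^{-k}\D f)=(d-k)pb^{-k}$ gives the Hardy inequality
\begin{equation}\label{eq:hardy}
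\tfrac{d-k}2\|wF\|_{L^2(b^{-k})}\le\|\D F\|_{L^2(b^{-k})}
\end{equation}
for $F$ with compact support in $\Sigma\setminus\{o\}$.

\begin{proof}[Proof of Proposition \ref{prop:coercive} for $n=3$]
Let $v=|\D G|^{1/2}$. Bochner's formula, the refined Kato inequality and $Ric\ge-\frac23a$ give $\Delta v\ge-\frac13av$ weakly away from $o$. Testing with $v\phi^2$, and using stability and \eqref{eq:hardy} with $k=0$, we find
\[
\tfrac16\int pv^2\phi^2\le\tfrac23\int|\D(v\phi)|^2\le\int v^2|\D\phi|^2 .
\]
Take $\phi=\chi^{3/2}b^{(1-k)/2}$, and note that $v^2=w/b$. Since $(1-k)^2/4<1/6$ in the given range, we can absorb to obtain $\int w^3\chi^3b^{-k}\le C\int w\chi|\D\chi|^2b^{-k}$. H\"older's inequality gives \eqref{eq:coercive}.
\end{proof}

For $n\ge4$ we need more notation. Put $\kappa=k-(n-4)$ and $s=k+2=d+\kappa$. Define the trace-free tensor
\[
H=\D^2f+2\,df\otimes df-\big(p+\tfrac\gamma na\big)g
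\]
and the densities
\begin{gather*}
P=p^2,\quad Y=pa,\quad Z=a^2,\quad X=|A\D f|^2,\quad U=H(\D f,\D f),\quad V=\ip{A^2}H,\\
J=-\tfrac12\ip{\D a}{\D f},\qquad\en=P+Z+|H|^2+|\D A|^2 .
\end{gather*}
For fixed $k$, write $F\preceq F'$ if for every $\delta>0$ there is $C$ such that
\[
\int(F-F')\chi^4b^{-k}\le\int\big(\delta\,\en\,\chi^4+C|\D\chi|^4\big)b^{-k}
\]
for all $\chi$ as in \eqref{eq:coercive}. Write $F\simeq F'$ if both $F\preceq F'$ and $F'\preceq F$. Such relations can be added and multiplied by positive constants. We will show that $\en\preceq0$, which implies \eqref{eq:coercive}.

If $|\mathcal X|\le C\en^{3/4}$, then $\dv\mathcal X-k\ip{\mathcal X}{\D f}\simeq0$ by Young's inequality. We apply this to the five vector fields
\begin{equation}\label{eq:fields}
p\D f,\qquad H\D f-\tfrac{n-1}n\gamma a\D f,\qquad\big(A^2-\tfrac a2g\big)\D f,\qquad a\D f,\qquad\tfrac12\D a .
\end{equation}
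The second of these equals $\D^2f(\D f)-\Delta f\,\D f+(n-1)p\D f$, and its divergence follows from the Ricci identity and $Ric=-A^2$. For the third we use that $A^2-\frac a2g$ is divergence-free, by the Codazzi equation. For the fifth we use Simons' identity $\frac12\Delta a=|\D A|^2-a^2$. Together with \eqref{eq:f} and $\frac12\D p=H\D f+(\frac\gamma na-p)\D f$, this gives, in order,
\begin{align}
U&\simeq\tfrac\kappa2P-\tfrac{n+2}{2n}\gamma Y,\label{eq:1}\\
|H|^2+(d-\kappa)U&\simeq X-\tfrac{n-1}n\gamma(2+\kappa)Y+\tfrac{n-1}n\gamma^2Z,\label{eq:2}\\
V&\simeq sX-\tfrac\kappa2Y+\tfrac d{2n}\gamma Z,\label{eq:3}\\
2J&\simeq(2-\kappa)Y+\gamma Z,\label{eq:4}\\
|\D A|^2&\simeq Z-kJ.\label{eq:5}
\end{align}

Next, for constants $\mu,m\ge0$, let $\Phi=\mu a+mp$ and $\xi=\D\Phi/(2\Phi)+\D f$, with $\xi=0$ where $\Phi=0$. Thus
\begin{equation}\label{eq:xi}
\Phi\xi=\mu\big(\tfrac12\D a+a\D f\big)+m\big(H+\tfrac\gamma nag\big)\D f .
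\end{equation}
Stability with the test function $\Phi^{1/2}\chi^2b^{-k/2}$ gives $a\Phi\preceq\Phi|\xi-\frac s2\D f|^2$. Expanding, and using \eqref{eq:xi} and \eqref{eq:1} in the cross term, we obtain
\begin{equation}\label{eq:S}
0\preceq\Phi|\xi|^2+\mu\Big(sJ+\tfrac{k^2-4}4Y-Z\Big)+m\Big(\tfrac{d^2-\kappa^2}4P-\big(1-\tfrac{s\gamma}2\big)Y\Big).
\end{equation}
For $m=0$, this and \eqref{eq:5} say that $|\D A|^2-|\D|A||^2\preceq\frac{k^2}4Y$. The refined Kato inequality $|\D|A||^2\le\frac n{n+2}|\D A|^2$, with \eqref{eq:4} and \eqref{eq:5}, then gives weighted estimates of Schoen--Simon--Yau type \cite{SSY}:
\begin{equation}\label{eq:SSY}
|\D A|^2\preceq\tfrac{n+2}8k^2Y,\qquad\big(1-\tfrac{k\gamma}2\big)Z\preceq\tfrac d8k(k+4)Y .
\end{equation}
Finally, we recall the standard inequalities
\begin{equation}\label{eq:alg}
|Sy|^2\le\tfrac{n-1}n|S|^2|y|^2,\qquad\big|A^2-\tfrac ang\big|^2\le\tfrac{d^2}{n(n-1)}Z,
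\end{equation}
valid for trace-free symmetric $S$ and $A$; for the second see \cite[Section 3.1]{HLW}.

\begin{proof}[Proof of Proposition \ref{prop:coercive} for $n\ge4$]
It is enough to show that $Y\preceq0$. Indeed, \eqref{eq:SSY} and $X\le Y$ then give $X\simeq Z\simeq|\D A|^2\simeq0$, so $U\simeq\frac\kappa2P$ and $|H|^2\simeq-\frac{\kappa(d-\kappa)}2P$. Inserting these in $\kappa U\le|H|^2+\frac{\kappa^2}4P$ gives $\kappa(2d-\kappa)P\preceq0$. As $0<\kappa<2d$, we conclude that $\en\preceq0$.

\medskip
\textbf{Case 1: $n=4,5$.} With $\mu=0$, \eqref{eq:S} and \eqref{eq:alg} give $Y\preceq\frac{n-1}n|H|^2+\frac{d^2-\kappa^2}4P$. By \eqref{eq:1}--\eqref{eq:3},
\[
V\simeq s|H|^2+\tfrac{\kappa(d^2-\kappa^2)}2P-\tfrac\kappa2Y\succeq\tfrac dn(n-\kappa)|H|^2+\tfrac32\kappa Y .
\]
On the other hand, $V\le\frac dn(n-\kappa)|H|^2+\frac d{4(n-1)(n-\kappa)}Z$ by \eqref{eq:alg}. In view of \eqref{eq:SSY}, we get $Y\preceq0$ as soon as
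\[
48(n-1)\kappa(n-\kappa)>d^2k(k+4).
\]
The difference of the two sides is concave in $\kappa$. It is positive at the endpoints, which are $\kappa=0.5,\,2.3$ for $n=4$ and $\kappa=0.1,\,2.45$ for $n=5$.

\medskip
\textbf{Case 2: $n=6$ and $\frac12\le\kappa\le\frac{13}5$.} For $n=6$, relations \eqref{eq:1}--\eqref{eq:3} give
\begin{equation}\label{eq:six}
|H|^2\simeq X-\tfrac{\kappa(4-\kappa)}2P+\tfrac{2-3\kappa}{20}Y+\tfrac1{120}Z,\qquad V\simeq sX-\tfrac\kappa2Y+\tfrac1{30}Z .
\end{equation}
Take $\mu=0$ and $m=1$ in \eqref{eq:S}. Then $\Phi|\xi|^2\le|H+\frac a{60}g|^2=|H|^2+\frac Z{600}$. Eliminating $X$ and $P$ as in Case 1,
\[
V\succeq(4-\kappa)|H|^2+\tfrac{\kappa^2+32\kappa-8}{20}Y-\tfrac{7\kappa}{600}Z .
\]
Since $V\le(4-\kappa)|H|^2+\frac2{15(4-\kappa)}Z$, by \eqref{eq:SSY} we need only
\[
\frac{\kappa^2+32\kappa-8}{20}>\Big(\frac2{15(4-\kappa)}+\frac{7\kappa}{600}\Big)\frac{10k(k+4)}{20-k}.
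\]
The left side is at least $\frac{33}{20}(\kappa-\frac14)$, which equals $0.4125$ and $3.8775$ at the endpoints. The right side is a product of positive increasing convex functions, hence convex. It is below $0.408$ and $3.23$ at the endpoints.

\medskip
\textbf{Case 3: $n=6$ and $0\le\kappa\le\frac12$.} We include $\kappa=0$ for later use. The tensor $\D A$ is totally symmetric and trace-free. The projection of $y\otimes A$ onto such tensors has squared norm $\frac13a|y|^2+\frac12|Ay|^2$. Hence, for $\nu>0$ and any vector $y$,
\begin{equation}\label{eq:K}
\ip{\D a}y\le\nu|\D A|^2+\tfrac1\nu\big(\tfrac13a|y|^2+\tfrac12|Ay|^2\big).
\end{equation}
Pairing $H$ with the symmetric trace-free part of $tA^2+m\,\xi\otimes\D f$, for a constant $t$, gives
\begin{equation}\label{eq:H}
2tV+2mH(\xi,\D f)\le|H|^2+\tfrac8{15}t^2Z+2tm\big(A^2-\tfrac a6g\big)(\xi,\D f)+\tfrac56m^2p|\xi|^2 .
\end{equation}
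In \eqref{eq:S}, write $\Phi|\xi|^2=2\ip{\Phi\xi}\xi-\Phi|\xi|^2$ and insert \eqref{eq:xi} in the first term. Apply \eqref{eq:H}, and apply \eqref{eq:K} with $y=\mu\xi-\sigma\D f$ for a constant $\sigma$. Then eliminate $|H|^2$, $V$, $|\D A|^2$ and $J$ by \eqref{eq:six}, \eqref{eq:5} and \eqref{eq:4}. The result is $0\preceq F$, where
\begin{multline*}
F=-\alpha Z+\vartheta Y-cP+(1-2ts)X-m'p|\xi|^2+\tfrac1\nu\big(\tfrac13a|y|^2+\tfrac12|Ay|^2\big)\\
+\mu a\big(2\ip\xi{\D f}-|\xi|^2\big)+m\big(2tA^2+(\tfrac1{30}-\tfrac t3)ag\big)(\xi,\D f).
\end{multline*}
Here $m'=m-\frac56m^2$ and, with $\eta=\sigma+\frac12(\nu k-\mu s)$,
\begin{align*}
\alpha&=\mu-\nu+\tfrac\eta{10}-\tfrac8{15}t^2+\tfrac t{15}-\tfrac1{120},\qquad\qquad c=\tfrac14(4-\kappa)(2\kappa-ms),\\
\vartheta&=\tfrac{2-3\kappa}{20}+t\kappa-\eta(2-\kappa)+\tfrac14\mu s\kappa-m\big(1-\tfrac s{20}\big).
\end{align*}

We claim that the parameters can be chosen so that
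\begin{equation}\label{eq:F}
F\le-0.003\,Y
\end{equation}
for all trace-free symmetric $A$ and all vectors $\D f$ and $\xi$. Choose an orthonormal basis in which $A^2$ is diagonal, with entries $ax_i$. Then $0\le x_i\le\frac56$. By continuity we may assume that all components $f_i$ of $\D f$ are non-zero, and we write $\xi_i=-\zeta_if_i$. Then
\begin{equation}\label{eq:bracket}
F=\sum_i\frac{f_i^2}p\Big[-\alpha a^2+B_{x_i}(\zeta_i)\,ap-(c+m'\zeta_i^2)p^2\Big],
\end{equation}
where $B_x(\zeta)=\vartheta+(1-2ts)x+R_x(\zeta)$ and
\[
R_x(\zeta)=\tfrac1\nu\big(\tfrac13+\tfrac x2\big)(\mu\zeta+\sigma)^2-\mu(\zeta^2+2\zeta)-m\big(2tx-\tfrac t3+\tfrac1{30}\big)\zeta .
\]
We use three sets of parameters. The number $\ell$ is auxiliary. The last two columns are upper bounds for the maxima of concave quadratics in $\zeta$.
\[
\begin{array}{c|c|ccccc|c|cc}
&\kappa&t&m&\mu&\nu&\sigma&\ell&R_0&R_{5/6}-\ell\zeta\\ \hline
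\mathrm{I}&[0,\,0.25]&0.25&0&0.3&0.3&0.63&0&0.4815&1.389\\
\mathrm{II}&[0.25,\,0.35]&0.2&0.08&0.165&0.15&0.34&0.065&0.2715&0.7526\\
\mathrm{III}&[0.35,\,0.5]&0.18&0.12&0.135&0.12&0.28&0.077&0.2274&0.5919
\end{array}
\]
The bracket in \eqref{eq:bracket} is affine in $x$. It is also convex in $\kappa$, since $\alpha$ is affine and the coefficients of $\kappa^2$ in $\vartheta$ and $-c$ are $\frac{2\nu-\mu}4>0$ and $\frac{2-m}4>0$. So it suffices to consider $x\in\{0,\frac56\}$ and the endpoints of the three intervals. There we find:
\[
\begin{array}{c|c|ccc|ccc}
&\kappa&\alpha\ge&c\ge&\vartheta\le&B_0\le&B_{5/6}-\ell\zeta\le&2\sqrt{\alpha c}\ge\\ \hline
\mathrm{I}&0&0.008&0&-0.56&-0.078&-0.004&0\\
\mathrm{I}&0.25&0.008&0.4687&-0.3728&0.109&0.079&0.122\\
\mathrm{II}&0.25&0.0144&0.15&-0.1833&0.089&-0.014&0.092\\
\mathrm{II}&0.35&0.0144&0.3212&-0.1419&0.130&-0.005&0.136\\
\mathrm{III}&0.35&0.014&0.1624&-0.1421&0.086&-0.021&0.095\\
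\mathrm{III}&0.5&0.014&0.4025&-0.0914&0.136&-0.016&0.150
\end{array}
\]
In every line $\ell^2\le4\alpha m'$. Hence $B_x(\zeta)\le2\sqrt{\alpha(c+m'\zeta^2)}-0.003$ in all cases, and the bracket is at most $-0.003\,ap$. This proves \eqref{eq:F}, and therefore $Y\preceq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid} for $n\le5$]
The exponent $k=k_n$ is reached, by Lemma \ref{lem:cont} and Proposition \ref{prop:coercive}. Let $u=|A|^{(q-2)/2}$. Simons' inequality gives $u\Delta u\ge c|\D u|^2-au^2$ weakly, with $c=\frac13,\frac12,\frac25$ for $n=3,4,5$. Combined with stability, this yields $c\int|\D u|^2\phi^2\le\int u^2|\D\phi|^2$. Take $\phi=\varphi b^{-k/2}$ and use \eqref{eq:hardy}. With all norms in $L^2(b^{-k})$,
\[
\sqrt c\,\|\varphi\D u\|\le\tfrac k2\|wu\varphi\|+\|u\D\varphi\|,\qquad\tfrac{d-k}2\|wu\varphi\|\le\|\varphi\D u\|+\|u\D\varphi\| .
\]
In each dimension $k_n^2<c(d-k_n)^2$. So $\|\varphi\D u\|+\|wu\varphi\|\le C\|u\D\varphi\|$, and stability gives $\||A|u\varphi\|\le C\|u\D\varphi\|$. Since $k<d$, cutting off at the pole costs nothing in this inequality, so we may take $\varphi=\chi_j^{q/2}$. By H\"older's inequality,
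\[
\int|A|^q\chi_j^qb^{-k}\le C\int|\D\chi_j|^qb^{-k}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid} for $n=6$]
Every $k\in(2,4\beta]$ is reached and satisfies $\en\preceq0$. Testing with $\theta\chi_j$ shows that $\int\theta^4\en\,b^{-k}<\infty$. The Michael--Simon inequality \cite{MS73} gives $\|u\|_{L^{12}}\le C\|\D u\|_{L^4}$. Applied to $u=\theta\chi_jb^{-k/4}$, it gives $\int\theta^{12}b^{-3k}<\infty$. Hence $v(t):=\h^6(\{b<t\})$ is finite, and
\begin{equation}\label{eq:vol}
\limsup_{t\to\infty}\frac{\log v(t)}{\log t}\le6 .
\end{equation}
For small $\delta>0$ let
\[
\psi=\min\{b^{-2},b^{-2-\delta}\},\qquad\Pi=\delta\int_{\{b>1\}}P\psi-\omega .
\]

\textbf{Claim:} $\liminf_{\delta\to0}\Pi\ge0$.

Let $\mu_i(t)=\int_{\{b=t\}}|\D b|^i$. We use Brendle's sharp inequality
\[
\int|\D u|\ge6^{5/6}\omega^{1/6}\|u\|_{L^{6/5}}
\]
for compactly supported $u$ \cite{Br21}, whose proof applies to minimal immersions. We also use that $\dv(b^{-5}\D b)=\gamma ab^{-4}\ge0$ away from the pole, where this vector field has flux $\omega$. Test both with $\zeta(b)\chi_j$, where $\zeta$ approximates the indicator function of $[0,t)$. By H\"older's inequality and the integrability just established, the terms containing $\D\chi_j$ tend to zero. Thus, for almost every $t$,
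\[
\mu_0\ge6^{5/6}\omega^{1/6}v^{5/6},\qquad\mu_1\ge\omega t^5,\qquad\mu_{-1}\le v' .
\]
H\"older's inequality gives $\mu_3\ge\mu_1^2/\mu_{-1}$ and $\mu_3\ge\mu_0^4/\mu_{-1}^3$. Therefore
\[
\mu_3\ge\mu_1^{1/2}\mu_0^3\mu_{-1}^{-5/2}\ge\omega t^5\Big(\frac{6v}{tv'}\Big)^{5/2}.
\]
By Jensen's inequality for the probability measure $\delta t^{-1-\delta}dt$ on $(1,\infty)$,
\[
\Pi+\omega=\int_1^\infty\delta t^{-6-\delta}\mu_3\,dt\ge\omega\Big(\frac16\int_1^\infty\delta t^{-\delta}(\log v)'\,dt\Big)^{-5/2}.
\]
The last integral is at most $\int_1^\infty\delta^2t^{-1-\delta}\log(v(t)/v(1))\,dt$, which is at most $6+o(1)$ by \eqref{eq:vol}. The claim follows.

\medskip
Near the pole we have $H=O(\varrho^{-1})$, so $E:=\int(Y+Z+|H|^2+|\D A|^2)\psi$ is finite. Put $\mathcal R=\sqrt\delta\,(E+\Pi+\omega)$. For each field $\mathcal X$ in \eqref{eq:fields}, integrate $\dv(\chi_j\psi\mathcal X)$ and let $j\to\infty$. This gives
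\[
\int\big(\dv\mathcal X-2\ip{\mathcal X}{\D f}\big)\psi=\delta\int_{\{b>1\}}\ip{\mathcal X}{\D f}\psi-(\text{flux of $\psi\mathcal X$ at }o).
\]
For $\mathcal X=p\D f$ the right side is $\Pi$. For the other four fields the flux vanishes and the right side is $O(\mathcal R)$, because $\delta p|H|\le\sqrt\delta\,(\delta P+|H|^2)$. Stability with the test function $|A|\chi_j^2\psi^{1/2}$ gives \eqref{eq:S} with $m=0$ and $\kappa=0$, integrated against $\psi$, up to an error $O(\mathcal R)$.

Thus, after integration against $\psi$, the relations \eqref{eq:4}, \eqref{eq:5}, \eqref{eq:SSY} and \eqref{eq:six} hold with $\kappa=0$ up to $O(\mathcal R)$, with one change: the expression for $|H|^2$ in \eqref{eq:six} acquires the term $-2\Pi$. In Case 3 this expression was used with coefficient one, and row I has $m=0$. So \eqref{eq:F} gives
\[
0.003\int Y\psi\le-2\Pi+C\mathcal R,
\]
while \eqref{eq:SSY} and \eqref{eq:six} give $E\le C\int Y\psi-2\Pi+C\mathcal R$. Consequently
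\[
E+C'\Pi\le C\sqrt\delta\,(E+\Pi+\omega)
\]
with constants $C,C'>0$ independent of $\delta$. By the claim, $E\to0$ as $\delta\to0$. But $E$ does not decrease when $\delta$ decreases. So $E=0$ and $A\equiv0$.
\end{proof}

%------------------------------------------------------------------
\section{The neck analysis}\label{sec:neck}

Let $M$ and $N$ be as in Theorem \ref{thm:main}. Distances and balls $B(x,t)$ in $M$ are intrinsic. Let $\eps=\eps(n)>0$ be a small constant, to be fixed in this section, and let $0<\rho\le\eps/\Lambda$. We assume that $\{|A|\ge\eps/\rho\}$ is compact.

On the set $\{|A|>\eps/\rho\}$ put $s(y)=\eps/|A|(y)$. Choose $y_1,y_2,\dots$ successively, with $y_i$ minimising $s$ among the points $y$ that satisfy $\dist(y,y_j)\ge s(y)$ for all $j<i$. By compactness the process stops, say after $T$ steps. We call $y_1,\dots,y_T$ the \emph{cores}, and we set
\[
s_i=s(y_i),\qquad r=\min\Big\{\rho,\ \min_i\big(s_i+\dist(y_i,\cdot)\big)\Big\},\qquad\Omega=\{r<\rho\}.
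\]
Then $\dist(y_i,y_j)\ge\max\{s_i,s_j\}$ for $i\ne j$, and so $r(y_i)=s_i$. The function $r$ is $1$-Lipschitz, and $|\D r|=1$ almost everywhere in $\Omega$. Every $y$ with $|A|(y)>\eps/\rho$ lies within distance $s(y)$ of a core with $s_i\le s(y)$. Hence
\begin{equation}\label{eq:Ar}
|A|\,r\le2\eps\qquad\text{on }M .
\end{equation}

Let $\tilde g=r^{-2}g$, with distance $\tilde d$, balls $\B_R(x)$ and volume $d\tilde V=r^{-n}dV$. This metric is complete, and $h=\log r$ is $1$-Lipschitz for it. By \eqref{eq:Ar} and elliptic estimates, each ball $B(x,r(x)/2)$ is a graph with uniform $C^3$ bounds after scaling. This has two standard consequences.
\begin{itemize}
\item We have $|\D A|\le Cr^{-2}$ and $C(R)^{-1}\le\tilde V(\B_R(x))\le C(R)$.
\item Consider a sequence of such data, with base points at which $\Lambda r\to0$, and rescale so that $r=1$ at the base points. A subsequence converges in $C^2$, on $\tilde g$-balls of every radius, to a connected minimal immersion in $\R^{n+1}$. The functions $r$ converge locally uniformly, and the limit is complete for $\tilde g$. It is two-sided, since a properly embedded hypersurface in a ball is two-sided.
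\end{itemize}

\begin{prop}\label{prop:rays}
If $\eps$ is small enough, the distribution $\m=\dv(r^{1-n}\D r)$ is a measure on $\Omega$, and for all $t>0$,
\[
\int_\Omega|A|^2r^{2-n}+|\m|(\Omega)+\tilde V\big(\Omega\cap\{t\le r\le et\}\big)\le CT .
\]
\end{prop}

\begin{proof}
A \emph{ray} is a maximal unit speed geodesic segment $[0,c)\to\Omega$ which starts at a core $y_i$ and along which $r=s_i+t$. Rays are minimising. Almost every point of $\Omega$ lies on exactly one ray: where $r$ is differentiable the direction of the ray is $\D r$, and no ray passes through a second core. So we can integrate over $\Omega$ in polar coordinates along the rays. Write the volume element as $r^{n-1}j\,dt\,d\theta$, and put
\[
\Theta=\sum_i\int_{S^{n-1}}\int_0^c(j')_+\,dt\,d\theta,\qquad\mathcal E=\int_\Omega|A|^2r^{2-n}.
\]
Since $j(0)=0$, the function $j$, extended by zero, has supremum at most $\int(j')_+$ and total variation $2\int(j')_+$. Integrating along the rays therefore gives
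\begin{equation}\label{eq:Theta}
\tilde V\big(\Omega\cap\{t\le r\le et\}\big)\le\Theta,\qquad\Big|\int r^{1-n}\ip{\D r}{\D F}\Big|\le2\Theta\sup|F|
\end{equation}
for Lipschitz $F$ with compact support in $\Omega$. In particular, $\int_\Omega(\Lambda r)^2d\tilde V\le C\eps^2\Theta$. It remains to show that $\Theta+\mathcal E\le CT$. In the next two claims $C$ does not depend on $\eps$.

\medskip
\textbf{Claim 1:} $\Theta\le CT+C\mathcal E+C\eps^2\Theta$.

We have $Ric\ge-\mathcal K$, where $\mathcal K=|A|^2+C\Lambda^2\le C\eps^2r^{-2}$. Consider a ray, with $s=s_i$. The second variation of length, with linearly growing fields, gives
\[
\frac{j'}j\le\frac{(n-1)s}{tr}+\frac1{t^2}\int_0^t\tau^2\mathcal K\,d\tau .
\]
The last term is at most $C\eps^2/r\le1/(2r)$. Hence $j\le(t/r)^{n-1}(r/s)^{1/2}$, and $j(t)\le C(t/\tau)^{1/2}j(\tau)$ for $s\le\tau\le t$. It follows that $\int_0^c\frac{sj}{tr}\,dt\le2$. It also follows that $\int_\tau^cjt^{-2}dt$ is at most $C/s$ for $\tau\le s$, and at most $Cj(\tau)/\tau$ for $\tau\ge s$. By Fubini's theorem,
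\[
\int_0^c(j')_+\,dt\le C+C\int_0^cr\mathcal Kj\,dt .
\]
Integrating over all rays proves the claim.

\medskip
\textbf{Claim 2:} $\mathcal E\le C\eps^2\Theta$.

Let $\eta=\eta(r)$ be a cut-off with compact support in $\Omega$, equal to $1$ for $r\le\rho/e$, with $|\eta'|\le C/r$. Put
\[
\mathcal E'=\int\eta^2|A|^2r^{2-n},\qquad L=-\int\eta^2r^{3-n}|A|\ip{\D|A|}{\D r},\qquad W=\int\eta^2r^{4-n}|\D|A||^2 .
\]
By \eqref{eq:Ar} and \eqref{eq:Theta} with $F=\eta^2r^2|A|^2$, both $\mathcal E'$ and $L$ equal $\mathcal E+O(\eps^2\Theta)$. Hence $W\ge2L-\mathcal E'\ge\mathcal E-C\eps^2\Theta$. Simons' inequality in $N$ \cite{SSY} implies
\[
\tfrac12\Delta|A|^2\ge\big(1+\tfrac1n\big)|\D|A||^2-C|A|^4-C\Lambda^4 .
\]
Multiply by $\eta^2r^{4-n}$, integrate by parts, and use Young's inequality on the term containing $\eta'$. This gives
\[
\big(1+\tfrac1{2n}\big)W\le(4-n)L+C\eps^2(\mathcal E+\Theta).
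\]
Therefore $(n-3+\frac1{2n})\mathcal E\le C\eps^2(\mathcal E+\Theta)$, and the claim follows because $n\ge3$.

\medskip
For small $\eps$, the two claims give $\Theta+\mathcal E\le CT$.
\end{proof}

The volume $\tilde V(\Omega)$ is not bounded in terms of $T$, because $\Omega$ may contain long necks. We now show that the necks are one-dimensional. Call $z$ a \emph{neck point} if it is not a core, $r(z)<e^{-20}\rho$, and $|\m|(\B_{20}(z))\le\eps$.

\begin{lemma}\label{lem:neck}
If $\eps$ is small enough, the following holds. Let $z$ be a neck point, and let $z'$ satisfy $\tilde d(z,z')\le10$ and $|h(z)-h(z')|\le1$. Then $\tilde d(z,z')\le5$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\eps\to0$ and blow up at $z$. The limit is flat by \eqref{eq:Ar}. Since $\Delta r^{2-n}=(2-n)\m$, the limit of $r^{2-n}$ is harmonic on $\B_{20}(z)$. Testing this equation with $\phi r^{2-n}$ shows that the local Dirichlet energies converge. So the gradients converge strongly, and $|\D r|=1$ in the limit.

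Thus $r$ is smooth and $\Delta r=(n-1)/r$. Bochner's formula gives $|\D^2r|^2=(n-1)/r^2$, which forces $\D^2r=(g-dr^2)/r$. Hence $\tilde g$ is locally the product metric on $\R\times S^{n-1}$, with $h$ as the first coordinate. As $n-1\ge2$, Myers' theorem shows that the component of the level set of $h$ through $z$ is compact, with diameter at most $\pi$. Its images under the gradient flow of $h$ cover $\B_{11}(z)$. So $\tilde d(z,z')\le\pi+1<5$ in the limit, a contradiction.
\end{proof}

We now fix $\eps$, and constants may depend on it from here on. For $m\ge1$, let $W_i(m)$ be the component of $\{|h-h(y_i)|<m\}$ that contains $y_i$.

\begin{prop}\label{prop:bands}
For all $m\ge1$ we have $\tilde V\big(\Omega\cap\bigcup_iW_i(m)\big)\le CmT$.
\end{prop}

\begin{proof}
Call two neck points \emph{adjacent} if they are at $\tilde d$-distance at most $5$ and their values of $h$ differ by at most $1$. A \emph{neck} is a class of the equivalence relation generated by adjacency.

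Consider a shortest chain $z_0,\dots,z_l$ of adjacent points with given endpoints. By Lemma \ref{lem:neck} and minimality, $|h(z_{i+1})-h(z_{i-1})|>1$ for $0<i<l$. So $h$ is monotone along the chain, and $|h(z_l)-h(z_0)|>1$ if $l\ge2$. Hence a neck meets each band $\{t\le h\le t+1\}$ in a set of $\tilde d$-diameter at most $5$, whose volume is at most $C$.

By Proposition \ref{prop:rays} and the bounded overlap of balls about separated points, the non-neck points of $\Omega$ form a set of volume at most $CT$. For the same reason, among the neck points within $\tilde d$-distance $1$ of a non-neck point, a maximal $1$-separated set $\mathcal Z$ has at most $CT$ elements.

Now let $y\in W_i(m)$ be a neck point. Follow a path in $W_i(m)$ from $y$ to $y_i$, and stop shortly before it first leaves the set of neck points. This shows that $y$ lies in the neck of some $z\in\mathcal Z$ with $|h(y)-h(z)|\le2m+1$. Each $z$ accounts for volume at most $Cm$.
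\end{proof}

%------------------------------------------------------------------
\section{The counting argument}\label{sec:count}

In this section we bound the number of cores by the index.

\begin{theorem}\label{thm:count}
There is $\rho_0=\rho_0(n)>0$ such that, if $\ind_\Lambda(M)<\infty$ and $\rho=\rho_0/\Lambda$, then $\{|A|\ge\eps/\rho\}$ is compact and $T\le C(n)\ind_\Lambda(M)$.
\end{theorem}

Compactness is clear when $M$ is closed. In general, $Q+\Lambda^2\int|\cdot|^2$ is non-negative outside a compact set. The stable Bernstein theorem \cite{CL24,CLMS,Ma24,HLW} and the usual point-picking argument then give $|A|\le C(n)\Lambda$ outside a larger compact set. So the first assertion holds whenever $\Lambda\rho$ is small.

Let $\ell\ge20$ be an integer. Call a core $y_i$ \emph{stable} if $Q+\Lambda^2\int|\cdot|^2\ge0$ on $\B_{3\ell}(y_i)$. Distinct cores are at $\tilde d$-distance at least $\log2$, so each of these balls meets at most $C(\ell)$ of the others. Hence
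\begin{equation}\label{eq:unstable}
\#\{\text{cores that are not stable}\}\le C(\ell)\ind_\Lambda(M).
\end{equation}

The ball $\B_{3\ell}(y_i)$ has diameter at most $6\ell\rho$ and area at most $C(\ell)\rho^n$. We can therefore choose $\rho_\ell\to0$ such that the following holds when $\rho=\rho_\ell/\Lambda$. The ball is two-sided, and the Sobolev inequality of Hoffman--Spruck \cite{HS74} applies on it with a dimensional constant. Moreover, if $y_i$ is stable, then
\begin{equation}\label{eq:hs}
\|\phi\|_{L^{2n/d}}\le C(n)\|\D\phi\|_{L^2},\qquad\int|A|^2\phi^2\le\big(1+\tfrac1\ell\big)\int|\D\phi|^2
\end{equation}
for all $\phi$ supported in the ball. In the second inequality, the terms of order $\Lambda^2\int\phi^2$ have been absorbed using the first. In the rest of this section, $C$ does not depend on $\ell$.

\begin{lemma}\label{lem:green}
Let $D\supset\B_1(y)$ be a relatively compact domain on which \eqref{eq:hs} holds, scaled so that $r(y)=1$. Let $G$ be the Dirichlet Green function of $\mathcal L$ on $D$ with pole $y$. For $\frac87\le\beta'\le\beta$,
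\begin{equation}\label{eq:G1}
\int_{D\setminus B(y,1/4)}\Big(|\D G^{\beta'/2}|^2+|A|^2G^{\beta'}+G^{n\beta'/d}\Big)\le C .
\end{equation}
If $n\le5$, then also, for all $t>0$,
\begin{equation}\label{eq:G2}
\int_{\{G>t\}}|A|^2\le Ct^{-1},\qquad\h^n(\{G>t\})\le Ct^{-n/d}.
\end{equation}
\end{lemma}

\begin{proof}
Since $d\gamma(1+\frac1\ell)\le0.42$, the operator $-\mathcal L$ is uniformly coercive on $H^1_0(D)$, and $G$ exists. Let $\varphi$ be the indicator function of the annulus $B(y,\frac14)\setminus B(y,\frac18)$. By \eqref{eq:hs}, the solution $u\in H^1_0(D)$ of $-\mathcal Lu=\varphi$ is bounded in $L^{2n/d}$. So $u(y)\le C$, which means that $\int G\varphi\le C$. By Harnack's inequality and interior estimates, $G+|\D G|\le C$ on the annulus.

Let $\theta$ be a cut-off which rises from $0$ to $1$ across the annulus. For $0<\tau<1$, put $F=G\max\{G,\tau\}^{\beta'/2-1}$. Testing the equation with $\theta^2F^2/G$ and using \eqref{eq:hs} gives
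\[
\frac{4(\beta'-1)}{\beta'^2}\int\theta^2|\D F|^2\le d\gamma\int|A|^2\theta^2F^2+C\le0.42\int\theta^2|\D F|^2+C .
\]
The coefficient on the left is at least $\frac7{16}>0.42$. Absorb, apply \eqref{eq:hs} to $\theta F$, and let $\tau\to0$. This proves \eqref{eq:G1}.

If $n\le5$, then $\mathcal L=\Delta$ and $\int|\D\min\{G,t\}|^2=d\,\omega t$. So \eqref{eq:G2} follows from \eqref{eq:hs}.
\end{proof}

For a stable core $y_i$, let $G_i$ be the Dirichlet Green function of $\mathcal L$ on $\B_\ell(y_i)$ with pole $y_i$, extended by zero. The scale-invariant quantity
\[
S_i(m)=\int_{W_i(m)\cap\{r<s_i/e\}}\big(s_i^dG_i\big)^\beta\Big(\frac r{s_i}\Big)^{n-q}d\tilde V
\]
measures how much of the small-scale geometry is seen from $y_i$. A single $S_i(m)$ may be large, but the symmetry of the Green function controls the average.

\begin{lemma}\label{lem:average}
For all $m\ge1$ we have $\sum_iS_i(m)\le Cm^2T$, where the sum runs over the stable cores.
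\end{lemma}

\begin{proof}
Fix $y\in\Omega$ and scale so that $r(y)=1$. Let $\mathcal I$ be the set of indices of stable cores with $y\in\B_\ell(y_i)$ and $e<s_i<e^m$. By Proposition \ref{prop:bands} it suffices to show that
\begin{equation}\label{eq:sum}
\sum_{i\in\mathcal I}\big(s_i^dG_i(y)\big)^\beta s_i^{q-n}\le Cm .
\end{equation}
For $i\in\mathcal I$, the domain $D=\B_{2\ell}(y)$ satisfies $\B_\ell(y_i)\subset D\subset\B_{3\ell}(y_i)$. So, unless $\mathcal I$ is empty, Lemma \ref{lem:green} applies to the Green function $G$ of $D$ with pole $y$. By symmetry and domain monotonicity, $G_i(y)\le G(y_i)$.

For a small $\delta=\delta(n)$, the balls $B_i=B(y_i,\delta s_i)$ are disjoint and $|A|\ge\eps/(2s_i)$ on $B_i$. Thus $\int_{B_i}|A|^2\ge s_i^d/C$. We also have $\dist(y,y_i)\ge s_i-1\ge s_i/2$. So $B_i$ misses $B(y,\frac14)$, and $G\ge G(y_i)/C$ on $B_i$ by Harnack's inequality.

If $n=6$, then \eqref{eq:G1} gives $\sum s_i^4G(y_i)^\beta\le C$. This implies \eqref{eq:sum}, because $4\beta-2\le4$.

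If $n\le5$, put $g_i=s_i^dG(y_i)$. The second estimate in \eqref{eq:G2} gives $g_i\le C$. The first shows that, for any $R$, at most $C/t$ indices satisfy both $R\le s_i<eR$ and $g_i>t$. As $\beta>1$, the sum of $g_i^\beta$ over each such range of $s_i$ is at most $C$. There are at most $m$ ranges and $q\le n$, so \eqref{eq:sum} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By \eqref{eq:unstable} it suffices to find $\ell=\ell(n)$ for which at most half of the cores can be stable. Suppose that for every $\ell$ there is an example in which more than half are stable. By Lemma \ref{lem:average},
\[
\sum_i\sum_{j\ge0}2^{-5j/2}S_i(2^j)\le CT .
\]
So each example has a stable core with $S_i(m)\le Cm^{5/2}$ for all $m\ge1$.

Blow up at these cores and let $\ell\to\infty$. We obtain a connected two-sided minimal immersion $\Sigma\to\R^{n+1}$, complete for $\tilde g$, with a base point $o$ at which $r=1$ and $|A|=\eps$. It is stable by \eqref{eq:hs}. By Lemma \ref{lem:green} and Harnack's inequality, the functions $G_i$ subconverge to a Green function $G$ with pole $o$ that satisfies \eqref{eq:G1}. Let $W(m)$ be the component of $\{|h|<m\}$ containing $o$. Fatou's lemma gives
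\begin{equation}\label{eq:limit}
\int_{W(m)\cap\{r<1/e\}}G^\beta r^{-q}\le Cm^{5/2}.
\end{equation}

We now construct an exhaustion as in Theorem \ref{thm:rigid}. Let $x\notin B(o,\frac12)$. The ball $B(x,r(x)/10)$ misses $B(o,\frac14)$, so Harnack's inequality and interior estimates give
\begin{equation}\label{eq:harnack}
|\D\log G|(x)\le\frac C{r(x)},\qquad G(x)^{n\beta/d}r(x)^n\le C\int_{B(x,r(x)/10)}G^{n\beta/d}.
\end{equation}
For large $L$ put $t=e^{-700L}$. By \eqref{eq:harnack} and \eqref{eq:G1}, we have $h\le CL$ on $\{G\ge t\}$. Also, the set $\{G\ge t,\ h\ge-2L\}$ contains no infinite sequence of centres of disjoint such balls, so it is compact.

Let $\zeta(u)=\min\{1,u_+\}$. Define
\[
\chi_L=\zeta(h/L+2)\,\zeta(G/t-1)
\]
on the component of $\{G>t,\ h>-2L\}$ containing $o$, and $\chi_L=0$ elsewhere. These functions form an exhaustion, and $\chi_L$ vanishes outside $W(CL)$. By \eqref{eq:limit}, the gradient of the first factor contributes at most $CL^{5/2-q}$ to $\int G^\beta|\D\chi_L|^q$. By \eqref{eq:harnack} and \eqref{eq:G1}, the gradient of the second contributes at most
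\[
Ce^{2(q-2)L}\,t^{\beta-8/7}\int_{\Sigma\setminus B(o,1/2)}|\D G^{4/7}|^2\le Ce^{-L}.
\]
Since $q\ge3$, both contributions tend to zero. Theorem \ref{thm:rigid} now gives $A\equiv0$, which contradicts $|A|(o)=\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\ind_\Lambda(M)<\infty$. Take $\rho=\rho_0/\Lambda$. By \eqref{eq:Ar}, the set $\{|A|>2\eps/\rho\}$ is contained in $\Omega$. By Proposition \ref{prop:rays} and Theorem \ref{thm:count},
\[
\int_\Omega|A|^n\le(2\eps)^{n-2}\int_\Omega|A|^2r^{2-n}\le CT\le C\ind_\Lambda(M).\qedhere
\]
\end{proof}

%------------------------------------------------------------------
\section{Curvature quantisation and proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
The geometry of $N$ is bounded by some $\Lambda$. The set $\{|A|\le C\Lambda\}$ contributes at most $(C\Lambda)^n\h^n(M)$ to $\A(M)$, so Theorem \ref{thm:main} gives the bound on $\A(M)$.

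Embed $N$ isometrically in a Euclidean space whose dimension depends only on $n$. The second fundamental form of $M$ in that space has norm at most $|A|+C(N)$. The Chern--Lashof inequality \cite{CL58} bounds the total Betti number by the total absolute curvature, hence by $C(n)\A(M)+C(N)\h^n(M)$. The last assertion follows from \eqref{eq:CT}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Rn}]
For the second inequality, let $\Lambda\to0$ in Theorem \ref{thm:main}. The first is the Cwikel--Lieb--Rozenblum inequality for $-\Delta-|A|^2$, which holds because of the Michael--Simon inequality; see \cite{BB90}.
\end{proof}

The last proof uses that Proposition \ref{prop:rays} controls a stronger quantity than the total curvature. The absence of curvature in the necks then follows by interpolation, in the spirit of Lin--Rivi\`ere \cite{LR02}.

\begin{proof}[Proof of Theorem \ref{thm:quant}]
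Increase $\Lambda$ so that it bounds the geometry of $N$, and take $\rho=\rho_0/\Lambda$. Each $M_k$ has at most $CI$ cores. Proposition \ref{prop:rays} gives, uniformly in $k$,
\begin{equation}\label{eq:unif}
\int_{\Omega_k}|A_k|^2r^{2-n}\le CI,\qquad\h^n\big(M_k\cap\{r<\tau\}\big)\le CI\tau^n\quad\text{for }\tau\le\rho .
\end{equation}

\textbf{The bubbles.} Let $x_k\in M_k$ with $r(x_k)\to0$, and let $\Sigma^\circ$ be a blow-up limit at these points. We claim that $\Sigma^\circ$ extends to a complete smooth minimal immersion $\Sigma$ after adding finitely many points.

The limit inherits the first and third bounds of Proposition \ref{prop:rays}. By the third, $h$ is proper on $\Sigma^\circ$. By the first and the bound on $\D A$, we have $|A|r\to0$ as $r\to0$. Only finitely many limits of cores lie in $\Sigma^\circ$. So a point at which $r$ is small lies on a limiting ray $c(t)$, parametrised by $t=r\in(0,t_0]$. The end $c(0)$ belongs to the finite set $\mathcal Y\subset\R^{n+1}$ of limits of the images of the cores. Since $|c''|\le|A|$,
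\[
c(t)-c(0)-tc'(t)=-\int_0^t\tau c''(\tau)\,d\tau=o(t).
\]
Hence the Euclidean distance $\varrho$ to $\mathcal Y$ satisfies $\varrho/r\to1$ and $|\D\varrho|\to1$ as $r\to0$. The region where $r$ is small thus consists of finitely many annular ends, foliated by compact level sets of $\varrho$.

After rescaling to the unit sphere, these level sets have bounded area and second fundamental form tending to zero. Their limits are coverings of equators $S^{n-1}$, and these are one-sheeted since $n\ge3$. So each end has density one at its point of $\mathcal Y$, and it is stationary across that point. By Allard's theorem \cite{Al72} it closes up to a smooth disc. This proves the claim.

\medskip
\textbf{The number of bubbles.} Suppose that the sequences $x_k^1,\dots,x_k^J$ have $r(x_k^\ell)\to0$, mutual $\tilde d$-distances tending to infinity, and non-flat limits $\Sigma_\ell$. Points have zero capacity, so the index of $\Sigma_\ell$ can be computed with functions compactly supported in $\Sigma_\ell^\circ$. These functions transplant to disjoint regions of $M_k$, where their Rayleigh quotients tend to $-\infty$. Thus $\sum_\ell\ind(\Sigma_\ell)\le I$. By Corollary \ref{cor:Rn}, each $\Sigma_\ell$ has index at least one and $\sum_\ell\A(\Sigma_\ell)\le CI$. In particular $J\le I$. We may therefore choose the family so that it cannot be enlarged along any further subsequence.

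\medskip
\textbf{No loss of curvature.} Let $\delta>0$. By maximality, there are $R$ and $\tau>0$ such that, for large $k$, we have $|A_k|r\le\delta$ on
\[
E_k=\{r<\tau\}\setminus\bigcup_\ell\B_R(x_k^\ell).
\]
By \eqref{eq:unif}, $\int_{E_k}|A_k|^n\le CI\delta^{n-2}$. The total curvature of $\B_R(x_k^\ell)$ tends to $\A(\Sigma_\ell)$ as first $k\to\infty$ and then $R\to\infty$. Hence
\begin{equation}\label{eq:quantr}
\lim_{\tau\to0}\limsup_{k\to\infty}\bigg|\int_{\{r<\tau\}}|A_k|^n-\sum_\ell\A(\Sigma_\ell)\bigg|=0 .
\end{equation}
The set $\{|A_k|>K\}$ lies in $\{r<2\eps/K\}$. Conversely, the part of $\{r<\tau\}$ where $|A_k|\le K$ has total curvature at most $CI(K\tau)^n$, which tends to zero with $\tau$ for fixed $K$. So \eqref{eq:quantr} implies \eqref{eq:quant}.

\medskip
\textbf{Bounded area.} If the areas are bounded, then for each $\tau>0$ the sets $M_k\cap\{r\ge\tau\}$ have bounded area and curvature. Along a subsequence they converge smoothly, for all $\tau$, and in the limit they exhaust a minimal immersion $M_\infty^\circ$ in $N$. The removal of singularities above applies to each of its components, working in normal coordinates of $N$. Each completed component is a closed minimal immersion and so has area bounded below. There are therefore finitely many, and together they form a closed immersion $M_\infty$. Varifold convergence follows from the second bound in \eqref{eq:unif}. The identity $\lim\A(M_k)=\A(M_\infty)+\sum_\ell\A(\Sigma_\ell)$ follows from \eqref{eq:quantr}.
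\end{proof}

\end{document}
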